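\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[Two-generator knots of large volume]
{Two-generator hyperbolic knots of large volume have tunnel number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cusped hyperbolic $3$-manifold with two-generator fundamental group has Heegaard genus two as soon as its volume exceeds a universal constant. In particular, Scharlemann's conjecture that two-generator knots have tunnel number one holds for all hyperbolic knots of large volume.
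\end{abstract}
\maketitle

\section{Introduction}

In \cite{Ad}, building on Boileau and Zimmermann \cite{BZi}, Adams showed that $2$-bridge link complements are the only finite volume hyperbolic $3$-manifolds whose groups are generated by two parabolic elements. For arbitrary generators, the corresponding statement is Scharlemann's conjecture that a knot with two-generator group has tunnel number one \cite[Problem~1.73]{Ki}. It is known for Montesinos knots \cite{KS} and for certain satellite knots \cite{BJ} (see also \cite{BW}). More generally, one asks whether a hyperbolic $3$-manifold of rank two has Heegaard genus two. This fails for Seifert manifolds \cite{BZ}, and Li \cite{Li} found hyperbolic manifolds of larger rank whose rank and genus differ.

The closest earlier result is due to Agol (see \cite{So}). For each $\varepsilon>0$, all but finitely many closed hyperbolic $3$-manifolds of rank two and injectivity radius at least $\varepsilon$ have genus two. Biringer and Souto \cite{BS} described the manifolds of any bounded rank under the same assumption on the injectivity radius.

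The aim of this paper is to treat manifolds of rank two with no assumption on short geodesics. For cusped manifolds we obtain genus two whenever the volume is large.

Our starting point is the method of Lee and Sakuma \cite{LS} (see also \cite{ALSS}). Following a suggestion of Boileau, they locate a generating pair by means of the involution inverting it. They then use small cancellation theory to show that candidates other than the tunnels generate free groups. We take the same two steps for arbitrary generators, with a handlebody in place of their arc. The small cancellation condition will come from volume instead of a presentation.

All $3$-manifolds are orientable. The letter $M$ denotes a complete hyperbolic $3$-manifold of finite volume, which we compactify by tori in topological statements. A connected subset of a manifold is {\it non-elementary} if its fundamental group has non-abelian image. Fix $k_0\ge 2$ so that $k_0/2$ is at least the constant of the chopping theorem recalled in Lemma~\ref{lem:wide}. A compact non-elementary domain $U$ with smooth boundary is {\it $\lambda$-wide} if the principal curvatures of $\partial U$ lie in $[-k_0,k_0]$ and
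\[
\vol(U)\ge \lambda\,(1+\area(\partial U)).
\]
A genus two handlebody $Y\subset M$ is {\it generating} if one of the following holds.
\begin{enumerate}
\item[(G1)] $\pi_1(Y)\to\pi_1(M)$ is onto.
\item[(G2)] $Y$ meets a cusp neighborhood $V$ in two essential annuli of $\partial V$, whose cores represent a basis of $\pi_1(Y)$. Moreover, $\pi_1(M)$ is generated by $\pi_1(Y)$ and one loop, which consists of a path in $\partial Y$ and a path in $V$, each joining the two annuli.
\end{enumerate}

\begin{theorem}\label{thm:A}
There is $\lambda_0>0$ with the following property. Suppose that a generating handlebody in $M$ contains a $\lambda_0$-wide domain in its interior. Then the Heegaard genus of $M$ is two if $M$ has a cusp, and at most three if $M$ is closed.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $\lambda>0$. If $\pi_1(M)$ has rank two and $\vol(M)$ is sufficiently large, then some generating handlebody in $M$ contains a $\lambda$-wide domain in its interior.
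\end{theorem}

Together they give our main result.

\begin{theorem}\label{thm:main}
There is a constant $v_0$ with the following property. Let $M$ be a finite volume hyperbolic $3$-manifold such that $\pi_1(M)$ is generated by two elements and $\vol(M)>v_0$. If $M$ has a cusp, then $M$ has Heegaard genus two. If $M$ is closed, then $M$ has Heegaard genus at most three.
\end{theorem}

\begin{corollary}\label{cor:knot}
A hyperbolic knot of volume greater than $v_0$ has a two-generator group if and only if it has tunnel number one.
\end{corollary}

The constant $v_0$ comes from a compactness argument and is not explicit. The conjecture remains open for the hyperbolic knots of volume at most $v_0$, whose exteriors are Dehn fillings of finitely many manifolds.

We close the introduction by noting two further debts. Passing to a geometric limit based at short generators is the strategy of Agol and of \cite{So,BS}. That a handlebody attached by a complicated map is $\pi_1$-injective was proved by Lackenby \cite{La} for a fixed simple manifold, and Theorem~\ref{thm:A} rests on a uniform version of this phenomenon.

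\section{Half-turns associated with generating pairs}

\begin{proposition}\label{prop:short}
There is a constant $c_0$ with the following property. For each two-generator torsion-free lattice $\Gamma<\mathrm{PSL}(2,\mathbb C)$, there are half-turns $e_0,e_1,e_2$ and a point $x\in\HH$ such that $a=e_1e_0$ and $b=e_2e_0$ generate $\Gamma$, and one of the following holds.
\begin{enumerate}
\item[{\rm (I)}] Some nontrivial powers of $a$ and of $b$ move $x$ at most $c_0$.
\item[{\rm (II)}] Both $e_2$ and some nontrivial power of $a$ move $x$ at most $c_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Any generating pair $\{a,b\}$ is inverted by a half-turn $e_0$ \cite[Section~5.4]{Th}. The half-turns $e_0$, $e_1=ae_0$ and $e_2=be_0$ generate a lattice $\hat\Gamma$ containing $\Gamma$ with index two. Conversely, any three half-turns generating $\hat\Gamma$ give a generating pair of $\Gamma$ in this way. Neither lattice is a nontrivial free product.

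We use the following case of a theorem of Kapovich and Weidmann \cite[Theorem~2.4]{KW}. For a nontrivial group $A$ of isometries, let $X(A)$ be the convex hull of its limit set and of the points moved at most $100\delta$ by a nontrivial element of $A$. Here $\delta$ is the hyperbolicity constant of $\HH$. Suppose that $A_1,\dots,A_m$, with $m\le 3$, do not generate their free product. Then two of the sets $X(A_i)$ are within a universal distance, after a sequence of moves each of which conjugates one $A_i$ by an element of the group generated by the others. For $m=2$ these moves do not change the distance.

Applying this to the groups $\langle e_i\rangle$, we may assume that the axes of $e_0$ and $e_1$ are at bounded distance. Put $D=\langle e_0,e_1\rangle$. The set of points moved a suitably bounded amount by $a$ is a tube or horoball, and it meets every axis of a half-turn of $D$. Hence each point of $X(D)$ is moved a bounded amount by a nontrivial element of $D$.

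Now apply the theorem to $D$ and $\langle e_2\rangle$. Either (II) holds, or the axis of a half-turn in $D$ is at bounded distance from that of $e_2$. In the latter case, take this half-turn as $e_0$, keeping $a$ fixed. Then $a$ and $b$ both have bounded translation length, and the theorem for $\langle a\rangle$ and $\langle b\rangle$ gives (I).
\end{proof}

\section{Tori and embedded handlebodies}

Every torus in $M$ separates, and one of its sides is a cusp neighborhood, a solid torus, or a knot exterior contained in a ball. Such a knot exterior can be replaced by a solid torus without changing the topological type of $M$. A non-elementary set disjoint from the torus lies on the other side. This proves (1) below, and (2) follows by applying (1) to the union of $Y$ and a $2$-handle.

\begin{lemma}\label{lem:tori}
{\rm (1)} If $E\subset M$ is a non-elementary submanifold bounded by tori, then $M$ is obtained from $E$ by Dehn filling some of these tori.

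{\rm (2)} Let $Y\subset M$ be a non-elementary handlebody or compression body of genus two, with $\partial_-Y\subset\partial M$. If $\partial_+Y$ compresses in the complement of $Y$, then $M$ has Heegaard genus two.
\end{lemma}

\begin{lemma}\label{lem:sub}
Let $R$ be a compact non-elementary submanifold of an open handlebody. If $\partial R$ is a connected surface of genus two, then $R$ is a handlebody.
\end{lemma}

\begin{proof}
The surface $\partial R$ is compressible, and a torus in a handlebody bounds a solid torus or lies in a ball. If $\partial R$ compressed to the outside, then $R$ would lie inside a torus and be elementary. So $R$ is the union of a $1$-handle and one or two pieces, each bounded by a torus. If a piece lay in a ball, the image of $\pi_1(R)$ would be cyclic. Hence the pieces are solid tori.
\end{proof}

We will use Gabai's theorem that the Thurston norm can be computed with singular surfaces, and hence is multiplicative under finite coverings \cite[Corollary~6.18]{Ga}. By doubling, it applies to homology relative to essential annuli and tori in the boundary.

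\begin{proposition}\label{prop:embed}
Let $W$ be a compact irreducible atoroidal $3$-manifold, and let $T\subset\partial W$ be a $\pi_1$-injective once-punctured torus. Every two-generator subgroup $F$ of $\pi_1(W)$ containing $\pi_1(T)$ is carried by an embedded genus two handlebody which meets $\partial W$ in $T$.
\end{proposition}

\begin{proof}
The group $\pi_1(W)$ is Kleinian of infinite covolume. So $F$ is free of rank two \cite[Theorem~VI.4.1]{JS} and separable \cite{Ag}. The corresponding cover has a compact core $Y$ meeting the boundary exactly in $T$ \cite{Mc}. It is a genus two handlebody, and its frontier $T'$ is a once-punctured torus. Since $\partial T'$ is nontrivial, $T'$ is incompressible.

An essential annulus in $Y$ misses an essential disk, so its core is a power of a primitive element and is not homotopic to $\partial T'$. Also, $T'$ cannot contain the horizontal boundary of an $I$-bundle of negative Euler characteristic. Hence the characteristic pair \cite{JS} of $(Y,T')$ yields the following. Either there is no essential annulus with boundary in $T'$, or all such annuli are homotopic into one solid torus $V_u$, cut off by an essential annulus with core $u$. Put $Y^-=Y$ in the first case and $Y^-=\overline{Y-V_u}$ in the second. Then $Y^-$ is a genus two handlebody. In the second case $u$ is primitive in $\pi_1(Y^-)$, because $F$ is free.

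By separability, $Y$ embeds in a finite cover $W_1$ of $W$. Let $\tilde W$ be a finite regular cover of $W$ which covers $W_1$. Let $R$, $R^-$ and $S$ be the preimages in $\tilde W$ of the subsets $Y$, $Y^-$ and $T'$ of $W_1$.

\medskip
\noindent{\bf Claim.} {\it If a deck transformation $g$ of $\tilde W\to W$ does not cover the identity of $W_1$, then $R^-$ can be isotoped off $gR$.}

\medskip
The sets $R$ and $gR$ meet $\partial\tilde W$ in disjoint unions of components of the preimage of $T$. Arrange that $S$ and $gS$ meet in essential circles. The surface $T$ is norm-minimizing relative to an annulus about $\partial T$, and hence so is any union of components of its preimage. The frontier of $R\cup gR$ is homologous to such a union, of Euler characteristic $2\chi(S)$. Therefore the remaining pieces, $S\cap gR$ and $gS\cap R$, are annuli. The annuli $gS\cap R$ are parallel into $S$ or isotopic into the preimage of $V_u$, so $R^-$ can be moved off $gS$. Every component of $R^-$ meets $\partial\tilde W$ outside $gR$. This proves the claim.

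Now give the frontiers of $Y$ and $Y^-$ in $W_1$ least area, for a metric lifted from $W$ and with distinct parallel boundary curves. Their lifts have least area, and least area surfaces which can be made disjoint are disjoint \cite{FHS}. Thus $R^-\cap gR=\emptyset$ for all $g$ as in the claim. It follows that $Y^-$ embeds in $W$, and that $Y-Y^-$ maps to its complement $W^-$. This completes the first case.

In the second case, $F$ is generated by $\pi_1(Y^-)$ and a proper root of $u$ lying in $\pi_1(W^-)$. This root lies in a Seifert piece of the characteristic pair of $W^-$ and the frontier of $Y^-$. The piece is a solid torus, since $W^-$ is atoroidal. So the root is carried by a solid torus attached to $Y^-$ along an annulus about $u$. Since $u$ is primitive in $\pi_1(Y^-)$, the union is the required handlebody.
\end{proof}

\section{Volume of the complement of a handlebody}\label{sec:vol}

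In this section $Y\subset M$ is a non-elementary genus two handlebody, and $\Sigma=\partial Y$ is incompressible in $Z=\overline{M-Y}$. Let $\KK$ be the kernel of $\pi_1(\Sigma)\to\pi_1(Y)$. Then $\pi_1(M)=\pi_1(Z)/\langle\!\langle\KK\rangle\!\rangle$.

The manifold $Z$ is irreducible and $\chi(Z)=-1$. So its characteristic decomposition along annuli and tori has exactly one piece $G$ with $\chi(G)\neq0$. We assume in this section that $G$ is not an $I$-bundle. Then $G$ has a finite volume hyperbolic structure in which $G\cap\Sigma$ is totally geodesic, of area $4\pi$, and the rest of $\partial G$ consists of cusps. Its universal cover $\tilde G\subset\HH$ is bounded by disjoint planes.

Choose a pants decomposition of $G\cap\Sigma$ by geodesics of length at most the Bers constant. Together with the cores of the annuli $\Sigma-G$, it gives a pants decomposition $\PP$ of $\Sigma$.

The next lemma is an argument of Basmajian \cite{Ba}.

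\begin{lemma}\label{lem:planes}
Let $\Pi\ne\Pi'$ be boundary planes of $\tilde G$. The orthogonal projection of $\Pi'$ to $\Pi$ is a disk of area at most $4\pi$, or a horodisk covering a cusp of area at most $4\pi$. In the double $DG$ of $G$ along $G\cap\Sigma$, the geodesics of $\PP$ have disjoint embedded tubes of a universal radius.
\end{lemma}

\begin{proof}
Distinct planes $\Pi'$ have disjoint projections. So each projection, modulo its trivial or parabolic stabilizer, embeds in $G\cap\Sigma$. This gives the first assertion. Consequently a point of $\Pi$ which is very close to $\Pi'$ lies deep in a cusp, and so is not on a simple closed geodesic. The collar lemma in $\Pi$ now gives the second assertion.
\end{proof}

For a closed $3$-manifold $L$, let $v(L)$ be the total volume of the hyperbolic pieces in its geometric decomposition. For a metric with scalar curvature $s$, put $s_-=\max\{-s,0\}$. Perelman's computation of the Yamabe invariant (see \cite[Section~93]{KL} and \cite{AIL}) and H\"older's inequality give $v(L)\le\int_L(s_-/6)^{3/2}$ for every metric.

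\begin{lemma}\label{lem:scalar}
There is a constant $c_1$ with the following property. Let $L$ be a compact Riemannian $3$-manifold which has curvature $-1$ near $\partial L$, and whose boundary has principal curvatures in $[-k_0,k_0]$. Then the double $DL$ satisfies
\[
\tfrac12\, v(DL)\le\int_L(s_-/6)^{3/2}+c_1\area(\partial L).
\]
\end{lemma}

\begin{proof}
Let $g_0$ be the metric of $\partial L$. Attach a collar $\partial L\times[0,1]$ with metric $dt^2+w(t)^2g_0$. Here $w$ is a fixed positive function with $w(0)=1$ and $w'(0)=-k_0$, constant near $1$. The curvature of $g_0$ is bounded by the Gauss equation. So the collar has bounded scalar curvature, and volume proportional to $\area(\partial L)$.

At $t=0$ the mean curvature drops in the outward direction. By \cite[Proposition~3.1]{Mi}, the metric can therefore be smoothed in an arbitrarily thin neighborhood of $t=0$, by a $C^0$-small change, with scalar curvature uniformly bounded below. Now double and apply the inequality above.
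\end{proof}

\begin{proposition}\label{prop:lower}
If the interior of $Y$ contains a $\lambda$-wide domain $U$ with $\lambda\ge c_1$, then $\vol(M)\ge\vol(G)+\lambda$.
\end{proposition}

\begin{proof}
Let $L$ be $\overline{M-U}$, truncated along horotori of arbitrarily small area. Lemma~\ref{lem:scalar} gives $\frac12v(DL)\le\vol(M)-\lambda$.

Since $U$ is non-elementary, it meets every essential disk of $Y$. Hence the two copies of $\Sigma$ are incompressible in $DL$. The spheres and tori of the geometric decomposition of $DL$ can be chosen to miss both copies of $G$, and these copies lie in hyperbolic pieces. By Agol, Storm and Thurston \cite[Theorem~9.1]{AST}, the volume of a finite volume hyperbolic manifold is at least that of the acylindrical pieces, with geodesic boundary, in the complement of an essential surface. Thus $v(DL)\ge2\vol(G)$.
\end{proof}

\begin{proposition}\label{prop:upper}
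For each $m$ there is a constant $c_2(m)$ with the following property. If a nontrivial element of $\KK$ is represented by a loop crossing $\PP$ at most $m$ times, then $\vol(M)\le\vol(G)+c_2(m)$.
\end{proposition}

\begin{proof}
Let $G'$ be $G$ with all curves of $\PP$ made parabolic. Its double is the complement in $DG$ of the geodesics of $\PP$, which is hyperbolic \cite{Ko}. In the tubes of Lemma~\ref{lem:planes}, replace the warping functions $\sinh r$ and $\cosh r$ by fixed positive functions which agree with them near the boundary of the tube and equal $e^r$ for $r\le0$. The new metric has bounded curvature, and the modified part has volume proportional to the length of the geodesics. By Lemma~\ref{lem:scalar}, $\vol(G')-\vol(G)$ is bounded above by a universal constant.

The loop theorem gives an essential disk $\Delta\subset Y$ whose boundary is obtained from the given loop by cut and paste, and crosses $\PP$ at most $2m$ times \cite[Chapter~4]{He}. Let $Y_\Delta$ be a regular neighborhood of $\Sigma\cup\Delta$ in $Y$. There are only finitely many possibilities for the pair $(Y_\Delta,\PP)$, up to homeomorphism. For each of them, fix a knot in $Y_\Delta$ whose exterior $Y'$ is irreducible, boundary-irreducible, atoroidal and anannular \cite{My}. With $\PP$ parabolic, $Y'$ is hyperbolic with geodesic boundary.

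Both $G'$ and $Y'$ are bounded by thrice-punctured spheres, so they glue isometrically to a hyperbolic manifold of volume at most $\vol(G)+c_2(m)$. The submanifold $G\cup Y$ of $M$ is a Dehn filling of this manifold. By Lemma~\ref{lem:tori}(1), so is $M$. Since Dehn filling does not increase volume, the result follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

We use the following form of the small cancellation theorem. It is obtained in \cite[Section~5]{DGO} by coning off the translates of $\TT$ and applying the theorem on very rotating families.

\begin{proposition}\label{prop:sc}
Let a group $A$ act on a $\delta$-hyperbolic geodesic space, and let $\TT$ be a $\sigma$-quasiconvex subset with stabilizer $J$. Suppose that for all $r$ and all $g\notin J$, the $r$-neighborhood of $\TT$ meets $g\TT$ in a set of diameter at most $\omega(r)$. Then there is a number $\ell$, depending only on $\delta$, $\sigma$ and $\omega$, with the following property. If $J_0$ is normal in $J$, and every nontrivial element of $J_0$ moves every point of $\TT$ at least $\ell$, then $J/J_0$ embeds in $A/\langle\!\langle J_0\rangle\!\rangle$.
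\end{proposition}

Let $Y$ be a generating handlebody containing a $\lambda$-wide domain. In case (G2), the two annuli lift to parallel strips on a horosphere, and the path in $V$ joins two of these strips. If they are adjacent, add to $Y$ a collar of the annulus between them. This gives a handlebody satisfying (G1). So we assume in case (G2) that the two strips are not adjacent.

By Lemma~\ref{lem:tori}(2), we may assume that $\Sigma$ is incompressible in $Z$. Let $G$ be the piece of $Z$ with $\chi(G)=-1$.

\medskip
\noindent{\bf Case 1:} $G$ is an $I$-bundle. The components of $Z-G$ are bounded by tori, so they are cusp neighborhoods, solid tori, or knot exteriors in balls. If $M$ is closed, replace the knot exteriors by solid tori. Removing a vertical arc of $G$ then turns $Z$ into a union of solid tori and $1$-handles. Hence $M$ has genus at most three.

Suppose that $M$ has a cusp and (G1) holds. Let $B$ be a component of $\overline{Z-G}$ which is a cusp neighborhood. It meets $\Sigma$ in annuli whose cores $\gamma_i$ are pairwise non-parallel. If $\Sigma-B$ were incompressible in $Y$, then the free group $\pi_1(Y)$ would inject into $\pi_1(M)$, which is impossible. So an essential disk missing $B$ cuts $Y$ into one or two solid tori.

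Each $\gamma_i$ is nontrivial and not a proper power in $\pi_1(M)$, so it is a longitude. Two of these curves on the same solid torus would cobound an annulus, which extends through $B$ to an annulus in $M$. This annulus must separate, which forces the two curves to be parallel in $\Sigma$. Hence each solid torus carries at most one $\gamma_i$, and $Y\cup B$ is a compression body. Its complement contains an essential vertical disk of $G$, with both vertical sides on $B$. So Lemma~\ref{lem:tori}(2) applies.

Suppose that (G2) holds. Then $Y\cup V$ is a compression body. We may assume that $V$ lies in a component $B$ as above. Since $G$ has at most three vertical boundary annuli, one of the two frontier annuli of $V$ in $Z$ is parallel to one of them. Again the complement contains an essential vertical disk, and $M$ has genus two.

\medskip
\noindent{\bf Case 2:} $G$ is not an $I$-bundle. We show that $\lambda$ is bounded by a universal constant. All constants below are universal.

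Fix a small Margulis constant, and cone off the corresponding horoballs of $\tilde G$ by edges of length one. Since they are convex, the resulting space $\hat G$ is uniformly hyperbolic (see \cite{KR}). Each boundary plane $\Pi$ meets only the horoballs centered on $\partial\Pi$, and gives a {\it coned plane} $\hat\Pi\subset\hat G$.

Take one copy of $\hat G$, called a {\it block}, for each lift of $G$ to the universal cover of $Z$. Identify two cone points whenever their cusps face the same lift of a component of $Z-G$. The blocks are joined in the pattern of a tree. So they form a uniformly hyperbolic space $\XX$, on which $\pi_1(Z)$ acts.

By a {\it sheet}, we mean a connected union of coned planes with at most one in each block, equipped with its path metric. Since the frontier annuli of $G$ are essential, each lift of $\Sigma$ determines a sheet.

\medskip
\noindent{\bf Claim.} {\it For each sheet $\TT$, there is a uniformly coarsely Lipschitz retraction $\XX\to\TT$. It sends any sheet $\TT'$ having no plane in common with $\TT$ to a set of uniformly bounded diameter.}

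\begin{proof}[Proof of Claim]
On a block containing a plane $\hat\Pi$ of $\TT$, use the orthogonal projection to $\Pi$. It preserves the horoballs centered on $\partial\Pi$. Every other horoball is disjoint from $\Pi$ and has projection of diameter less than $2$. So the projection extends coarsely to the cones. Send any other block to the image of the cone point which separates it from the blocks of $\TT$.

The blocks containing planes of both sheets span a subtree, possibly empty. If two of them share a cone point, then this point lies on the planes of both sheets in each of the two blocks. Two disjoint planes have at most one ideal point in common. So either there is at most one such block, or all of these planes pass through a single cone point. By Lemma~\ref{lem:planes}, each of these planes of $\TT'$ has bounded image. The rest of $\TT'$ maps into these images, or to a single point.
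\end{proof}

Thus sheets are uniformly quasi-isometrically embedded, and sheets without a common plane have uniformly bounded overlaps.

Suppose that (G1) holds. Let $\TT$ be the sheet of a lift of $\Sigma$, with stabilizer $J=\pi_1(\Sigma)$. The free group $J/\KK$ maps onto $\pi_1(M)$, so it does not embed. By Proposition~\ref{prop:sc},
\begin{equation}\label{eq:short}
\text{some nontrivial $\kappa\in\KK$ moves a point of this sheet a bounded distance.}
\end{equation}

Suppose that (G2) holds. Let $J<\pi_1(Z)$ be generated by $\pi_1(\Sigma)$ and the given loop, and let $\TT$ be the $J$-orbit of the sheet of $\Sigma$. It is the image of a tree of copies of this sheet, joined in pairs at cone points. Because the two strips are not adjacent, the four planes at such a point go to four different blocks. So this tree immerses, and hence embeds, in the tree of blocks. It follows that $\TT$ is a sheet, and that $J$ is the HNN extension of $\pi_1(\Sigma)$ identifying the cores of the two annuli. The stabilizer of $\TT$ is $J$, and distinct translates have no plane in common.

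Let $J_0$ be the normal closure of $\KK$ in $J$. Then $J/J_0$ is the corresponding HNN extension of $\pi_1(Y)$. It is free of rank two and maps onto $\pi_1(M)$. By Proposition~\ref{prop:sc}, a nontrivial element of $J_0$ moves a point of $\TT$ a bounded distance. The quotient $\TT/J_0$ is a tree of copies of the sheet of $\Sigma$ modulo $\KK$, joined at points. So part of the resulting short loop closes up in a single copy and represents a nontrivial element of $\KK$. Thus \eqref{eq:short} holds again.

By the collar lemma, a path of bounded length in the sheet of $\Sigma$ crosses boundedly many lifts of $\PP$, where a passage through a cone point accounts for at most one. Hence $\kappa$ is represented by a loop crossing $\PP$ at most $m$ times, for a universal $m$. Propositions~\ref{prop:lower} and~\ref{prop:upper} now give $\lambda\le\max\{c_1,c_2(m)\}$. Any larger $\lambda_0$ satisfies Theorem~\ref{thm:A}. \qed

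\section{Limits of two-generator groups}

Let $M_n=\HH/\Gamma_n$ have rank two, with $\vol(M_n)\to\infty$. We pass to subsequences freely. Choose $a_n$, $b_n$ and $e_{i,n}$ as in Proposition~\ref{prop:short}, and conjugate so that $x$ is independent of $n$. Since two non-commuting elements of $\Gamma_n$ move $x$ a bounded amount, $x$ does not go deep into the thin part. So $\Gamma_n$ converges geometrically to a torsion-free Kleinian group $\Gamma_\infty$. The manifold $X=\HH/\Gamma_\infty$ has infinite volume, as otherwise the $M_n$ would be its Dehn fillings.

We recall the standard properties of geometric convergence (see \cite{Th,JM}). On each finitely generated subgroup of $\Gamma_\infty$, there are homomorphisms $\rho_n$ to $\Gamma_n$ converging to the inclusion. They are induced by almost isometric embeddings of compact subsets of $X$ in $M_n$. Under these embeddings, a cusp of $X$ corresponds to a Margulis tube or a cusp of $M_n$.

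In case (I), let $\alpha$ and $\beta$ be primitive elements of the geometric limits of $\langle a_n\rangle$ and $\langle b_n\rangle$. Then $\rho_n(\alpha)$ is a power of $a_n$. It equals $a_n^{\pm1}$ unless $\alpha$ is parabolic and $a_n$ is loxodromic. The same holds for $\beta$.

In case (II), put $D_n=\langle e_{0,n},e_{1,n}\rangle$. If half-turns of $D_n$ move $x$ a bounded amount, we take them as $e_{0,n}$ and return to case (I). So we assume that this does not happen. Then $D_n$ and $\langle a_n\rangle$ have the same limit, which is a cyclic parabolic group $\langle\alpha\rangle$. Indeed, otherwise $\langle a_n\rangle$ would act with quotient of bounded diameter on the invariant cylinder or horosphere through $x$, and this surface meets the axis of $e_{0,n}$. Put $e=\lim e_{2,n}$ and $\beta=e\alpha e$. Then $\rho_n(\beta)=b_n\rho_n(\alpha)^{-1}b_n^{-1}$.

In both cases $H_0=\langle\alpha,\beta\rangle$ is non-abelian of infinite covolume. So it is free of rank two \cite[Theorem~VI.4.1]{JS}. We enlarge it with the help of two lemmas. The first is a variant of results of J{\o}rgensen and Marden \cite{JM}.

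\begin{lemma}\label{lem:survive}
Let $H$ be a non-elementary geometrically finite Kleinian group of infinite covolume, possibly with torsion. Let $P_1,\dots,P_s$ represent the stabilizers of its parabolic fixed points, and let $\rho_n$ be representations converging to the inclusion. Suppose that discrete elementary groups $Q_{j,n}\supset\rho_n(P_j)$ converge geometrically to $P_j$. Then, for large $n$, the group $A_n$ generated by $\rho_n(H)$ and the $Q_{j,n}$ is not a lattice.
\end{lemma}

\begin{proof}
Choose $P_j$-invariant horoballs $B_j$ with disjoint $H$-translates, and points $x_j\in\partial B_j$. To each coset $hP_j$ in a Cayley graph of $H$, attach a copy of $B_j$ by joining $hp$ to $px_j$ with an edge for all $p\in P_j$. By geometric finiteness, the orbit map from the resulting space $\YY$ to $\HH$ is a quasi-isometric embedding. Its image is not coarsely dense.

Construct $\YY_n\to\HH$ in the same way from $A_n$, the images of the generators of $H$, the groups $Q_{j,n}$, and the $Q_{j,n}$-invariant tubes or horoballs with $x_j$ on their boundary. For large $n$, the elements of $Q_{j,n}$ of bounded displacement are the images of the corresponding elements of $P_j$. So each ball about the identity in $\YY_n$ converges, with its map to $\HH$, to the corresponding ball in $\YY$. A ball far from $A_n$ lies in a single convex tube or horoball.

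Hence geodesics of $\YY_n$ map to local quasigeodesics, with fixed constants and on scales tending to infinity. By the local-to-global principle, the maps $\YY_n\to\HH$ are uniform quasi-isometric embeddings for large $n$. Their images are thus uniformly quasiconvex and converge to the image of $\YY$. If infinitely many $A_n$ were lattices, their images would be uniformly dense, a contradiction.
\end{proof}

\begin{lemma}\label{lem:amalgam}
Let $H<\Gamma_\infty$ be geometrically finite with $\chi(H)=-1$. Let $P$ be a rank one cusp subgroup of $H$, and let $P'=P\times\langle\mu\rangle<\Gamma_\infty$ have rank two. Then $H'=\langle H,P'\rangle$ equals $H*_PP'$.
\end{lemma}

\begin{proof}
Let $H$ have $k$ rank one cusps. By Marden's stability theorem \cite{Ma}, its small deformations keeping all parabolics parabolic form a space of complex dimension $3-k$.

Since $H'$ has infinite covolume, $\chi(H')\le-1$. By \cite[Theorem~5.6]{Th}, its deformations keeping the rank two cusps parabolic form a space of dimension at least $3$. Impose $k-1$ further equations, so that the other rank one cusps of $H$ stay parabolic. The dimension is still at least $4-k$. Hence $H'$ has a curve of deformations which are the inclusion on $H$.

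Put the fixed point of $P$ at $\infty$. Along this curve, $\mu$ is the translation by a number $\tau$ taking infinitely many values. So a relation in $H'$ holds identically in $\tau$. Consider a reduced word $h_0\mu^{n_1}h_1\cdots\mu^{n_s}h_s$ with $s\ge1$. The elements $h_1,\dots,h_{s-1}$ lie outside $P$, so their lower left entries are nonzero. The word is therefore a matrix polynomial in $\tau$ of degree $s$, and is not a relation.
\end{proof}

We construct groups $H_0<H_1<\cdots<\Gamma_\infty$ of Euler characteristic $-1$, stopping as soon as one of them is geometrically infinite. For a rank one cusp subgroup $P$ of $H_i$, put $Q_n(P)=\rho_n(P)$, with one exception. In case (I), put $Q_n(\langle\alpha\rangle)=\langle a_n\rangle$ and $Q_n(\langle\beta\rangle)=\langle b_n\rangle$, and likewise for conjugates.

Let $P'$ be the geometric limit of $Q_n(P)$. The quotient $P'/P$ is torsion-free. For $\alpha$ and $\beta$ this holds by their choice, and otherwise it holds because $\rho_n(P)=Q_n(P)$. If $P'\ne P$, we call $P$ {\it unstable}. In this case $P'$ has rank two and $\rho_n(P')=Q_n(P)$ for large $n$, and Lemma~\ref{lem:amalgam} allows us to put $H_{i+1}=H_i*_PP'$. The other cusp subgroups of $H_i$ remain maximal and pairwise non-conjugate in $H_{i+1}$.

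We proceed in rounds. In each round we enlarge, one at a time, all cusps which are unstable at its beginning.

\begin{proposition}\label{prop:chain}
Either the sequence ends with a geometrically infinite group, or it is infinite.
\end{proposition}

\begin{proof}
Otherwise we reach, between rounds, a geometrically finite group $H_i$ with no unstable cusp. In case (I), Lemma~\ref{lem:survive} shows that $\Gamma_n$ is not a lattice.

In case (II), the half-turn $e$ normalizes $H_i$ and exchanges the cusps of $\alpha$ and $\beta$. Apply Lemma~\ref{lem:survive} to $\langle H_i,e\rangle$, using $D_n$ at the cusp of $\alpha$ and the images under $\rho_n$ at the other cusps. It shows that $\hat\Gamma_n=\langle D_n,e_{2,n}\rangle$ is not a lattice. Both conclusions are absurd.
\end{proof}

\begin{lemma}\label{lem:fill}
Fix $i$, and let $n$ be large. Fill each rank two cusp of $N_i=\HH/H_i$ along the slope killed by $\rho_n$. The result is an open handlebody of genus two. Its group has a basis consisting of $\alpha$ and $\beta$, where each of these is replaced by a root mapping to $a_n^{\pm1}$ or $b_n^{\pm1}$ if its cusp has been enlarged.
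\end{lemma}

\begin{proof}
Enlarging $P$ changes the filled group by amalgamating $Q_n(P)$ along $P$. This has no effect, except that it adjoins a root to a basis element when $P$ is $\langle\alpha\rangle$ or $\langle\beta\rangle$. So the group is free of rank two, and the lemma follows from tameness \cite{CG} and the Poincar\'e conjecture.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}

It suffices to find the required handlebody in $M_n$ for some large $n$. Put $H=\bigcup H_i$ and $N=\HH/H$. Let $C$ be the convex core of $N$, and let $p:N\to X$ be the covering. Apart from tori, the boundary of a compact core of $N_i$ is one surface of genus two, on which the rank one cusps form a multicurve.

\begin{lemma}\label{lem:exit}
One of the following holds.
\begin{enumerate}
\item[{\rm (A)}] $C=N$.
\item[{\rm (B)}] The boundaries of the rank one cusps meet $C$ in one half-infinite annulus and at most one compact annulus. The truncated surface $\partial C$, together with the compact annulus if there is one, is a once-punctured torus.
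\end{enumerate}
Moreover, there are finite area pleated surfaces $S_i\to C$, with $\chi(S_i)=-2$ in case {\rm(A)} and $\chi(S_i)=-1$ in case {\rm(B)}, having the following properties.
\begin{enumerate}
\item[{\rm (i)}] They leave every compact set.
\item[{\rm (ii)}] For each $r$ and large $i$, no essential loop of length at most $r$ in $S_i$ is null-homotopic in $N$.
\item[{\rm (iii)}] $S_i$ and $\partial C$ bound an integral chain of finite volume in $C$, which is positive on any given compact subset of the interior of $C$ for large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $H$ is finitely generated. By \cite{CG,Ca}, its geometrically infinite ends are simply degenerate, and we take for $S_i$ pleated surfaces exiting these ends. If $\partial C\ne\emptyset$, the parabolic multicurve disconnects the genus two surface. A degenerate end is not a pair of pants, so it is a once-punctured torus. This gives (B).

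Suppose next that the sequence is infinite. Let $C_i$ be the convex core of $N_i$. The preimages $\tilde C_i\subset\HH$ increase and converge to $\tilde C$. In a free product decomposition of $H_i$, both factors have Euler characteristic zero, and so are abelian. For $i\ge3$ there are too many rank two cusps for this. So $\partial C_i$ is incompressible, and it has area $4\pi$.

It follows that $\area(\partial C)\le4\pi$. Each component of $\partial\tilde C$ thus lies in the convex hull of the limit set of its finitely generated stabilizer. Hence $\partial C$ is a union of components of $\partial C_i$ for large $i$. Let $S_i$ be the union of the other components. Then (ii) and (iii) hold.

A cusp adjacent to $\partial C$ is never enlarged. So, if $\partial C\neq\emptyset$, its complement in the genus two surface contains a non-peripheral curve, namely the next one to be enlarged. This gives (B).

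To prove (i), suppose that points $y_i\in S_i$ map into a compact subset of $N$. Choose lifts $\tilde y_i\in\partial\tilde C_i$, and $g_i\in H$ such that $g_i\tilde y_i$ is bounded. The point $y_i$ is in a fixed thick part of $S_i$, so two non-commuting elements of $H_i$ move $\tilde y_i$ a bounded amount. Their conjugates by $g_i$ belong to a finite subset of $H$, and so lie in $H_i$ for large $i$. Since $H$ is obtained from $H_i$ by amalgamations along cyclic groups, this forces $g_i\in H_i$. Thus the points $g_i\tilde y_i\in\partial\tilde C_i$ accumulate on $\partial\tilde C$. But near a point of $\partial\tilde C$, the sets $\tilde C_i$ and $\tilde C$ agree for large $i$. So $y_i\in\partial C$, a contradiction.
\end{proof}

The next two lemmas replace the covering theorem, which does not apply when $H$ is infinitely generated.

\begin{lemma}\label{lem:proper}
The map $p|_C:C\to X$ is proper.
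\end{lemma}

\begin{proof}
Suppose not. Since the thick part of $\partial C$ is compact, some small ball $B\subset X$ has infinitely many disjoint lifts to the interior of $C$. By Lemma~\ref{lem:exit}, any number $m$ of them lie in one component of $C-S_i$, of finite volume and perimeter at most $4\pi$. Let $w(y)$ be the number of preimages of $y\in X$ in this component. Then $w$ is integrable, $w\ge m$ on $B$, and the perimeters of the sets $\{w\ge j\}$ add up to at most $4\pi$.

A thick part of $X$ containing $B$ is connected and non-compact. For $1\le j\le m$, slide $B$ through it until exactly half of $B$ lies in $\{w\ge j\}$. The isoperimetric inequality in the ball bounds the perimeter of this set below, independently of $j$ and $m$. This is impossible for large $m$.
\end{proof}

Let $X^0$ be the complement of the $\varepsilon$-thin cusps of $X$. We take $\varepsilon$ so small that $\partial C$ meets their preimages only in standard neighborhoods of its own cusps. Put $C^0=C\cap p^{-1}(X^0)$.

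\begin{lemma}\label{lem:cut}
Every compact subset of $C^0$ lies in a compact connected submanifold $R\subset C^0$ bounded by a genus two surface and cusp tori, with the following properties.

In case {\rm(A)}, $p$ is a homeomorphism, and $R$ meets each rank one cusp in one annulus.

In case {\rm(B)}, the frontier of $R$ in $C^0$ is a once-punctured torus $T$. The map $p$ embeds $\overline{C^0-R}$ as one side of $p(T)$ in $X^0$, and no other point of $C$ maps to this side.
\end{lemma}

\begin{proof}
Choose a compact non-elementary submanifold $K\subset X^0$ whose interior contains the images of the given set and of $\partial C\cap C^0$. We may assume that $K$ meets each component of $\partial X^0$ in a whole torus, in one essential annulus, or not at all. We may also assume that it meets the images of all rank one cusps of $N$, and that the components $E_j$ of $\overline{X^0-K}$ are non-compact. Put $F_j=E_j\cap K$. By Lemma~\ref{lem:proper}, $p|_C$ is a covering of finite degree $d_j\ge0$ over $E_j$.

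Delete from $S_i$ the $\varepsilon$-thin components with parabolic core, map the rest to $X$, and push it vertically into $X^0$. Points move a bounded distance in the last step. So we obtain a singular surface in $(X^0,\partial X^0)$, of the same Euler characteristic, which misses $K$ for large $i$. By Lemma~\ref{lem:exit}(iii), its part in $E_j$ represents a positive multiple of $d_j[F_j]$ in $H_2(E_j,E_j\cap\partial X^0)$. Let $x_j$ be the Thurston norm of $[F_j]$. Gabai's theorem gives
\begin{equation}\label{eq:norm}
\sum_j d_jx_j\le|\chi(S_i)|.
\end{equation}

Represent $[F_j]$ by an embedded norm-minimizing surface $F_j'$. After capping trivial boundary curves and tubing opposite ones, $\partial F_j'$ is parallel to $\partial F_j$. A sphere, torus or incompressible annulus in $X^0$ cuts off a compact elementary piece, which cannot contain $K$. So we discard such components. What remains still separates $K$ from the ends of $E_j$, and in particular $x_j\ge1$.

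In case (A), all $d_j$ equal the degree $d$ of $p$. Cut $X^0$ along the $F_j'$, and let $R$ be the compact piece containing $K$. The Euler characteristic of its frontier is negative and equals $2\chi(R)$. By \eqref{eq:norm}, $d=1$ and $\chi(R)=-1$.

In case (B), \eqref{eq:norm} shows that exactly one $d_j$ is nonzero, and that $d_j=x_j=1$. Since $C$ has only one half-infinite annulus, $\partial F_j$ is connected. So $F_j'$ is a once-punctured torus. Its lift $T$ cuts off the required $R$.
\end{proof}

We extend $R$ and $T$ vertically into the cusps as far as needed. In case (B), fix one such pair $R_1$, $T_1$, with $R_1$ large. We call the side of $p(T_1)$ described in the lemma the {\it far side}.

\begin{lemma}\label{lem:wide}
There is a $2\lambda$-wide domain $U\subset X$ whose boundary has principal curvatures in $[-k_0/2,k_0/2]$. In case {\rm(B)}, it lies on the far side of $p(T_1)$.
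\end{lemma}

\begin{proof}
Write $A^{+}$ for the $1$-neighborhood of $A\subset X$. The chopping theorem of Cheeger and Gromov \cite{ChG} gives a universal constant $c$ and a smooth domain $U$ with $A\subset U\subset A^+$. The principal curvatures of $\partial U$ lie in $[-c,c]$, and $\area(\partial U)\le c\vol(A^+-A)$.

The volumes of the sets $p(S_i)^+$ are bounded. Indeed, let $r$ be the minimum of $1$ and the injectivity radius at $y\in S_i$. The ball of radius $1/2$ about $y$ has area at least a constant times $r$. By Lemma~\ref{lem:exit}(ii), the ball of radius $2$ about $p(y)$ has volume at most a constant times $r$. Now sum over a maximal $1$-separated subset of $S_i$.

Let $X'=X$ in case (A). In case (B), let $X'$ consist of the points on the far side at distance greater than $2$ from $p(T_1)$. Choose a compact non-elementary set $K'\subset X'$ of very large volume. For large $i$, let $A$ be the component of $X'-p(S_i)$ containing $K'$. It has finite volume by Lemma~\ref{lem:exit}(iii), and $\vol(A^+-A)$ is bounded independently of $K'$. This remains true after intersecting $A$ with a sufficiently large ball. Apply the chopping theorem, and take the component containing $K'$.
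\end{proof}

Let $R$ be as in Lemma~\ref{lem:cut}. We take it, and also $R_1$, so large that its group contains the group obtained after the first round, or all of $H$ if $H$ is finitely generated. Let $R(n)$ be obtained from $R$ by filling the cusp tori along the slopes killed by $\rho_n$. The manifold $R$ lifts to $N_i$ for large $i$. By Lemmas~\ref{lem:fill} and~\ref{lem:sub}, $R(n)$ is a genus two handlebody. Its group maps onto the free group of Lemma~\ref{lem:fill}, and hence isomorphically.

\medskip
\noindent{\bf Case (A).} Take $R$ to contain $U$ in its interior. For large $n$, the handlebody $R(n)$ embeds in $M_n$, and the image of $U$ is $\lambda$-wide.

In case (I), each of $a_n$ and $b_n$ is carried by $R(n)$, or else is a root of a basis element whose annulus lies on a Margulis tube. Attach these tubes along these annuli. In case (II), the annuli of $\alpha$ and $\beta$ lie on the same Margulis tube or cusp $V$. Moreover, $b_n$ is represented by a path in $\partial R(n)$ followed by a path in $V$. If $V$ is a cusp, then $R(n)$ satisfies (G2). If $V$ is a tube, attach it along both annuli.

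Attaching a solid torus along one or both annuli of a basis leaves the fundamental group free of rank two. So whenever tubes are attached, we obtain a genus two handlebody which carries $a_n$ and $b_n$. It satisfies (G1).

\medskip
\noindent{\bf Case (B).} If $\alpha$ and $\beta$ were both rank one cusps, they would give two non-separating parabolic curves, contrary to (B). So we are in case (I).

Choose a second pair $R_2\supset R_1$, $T_2$ such that $U$ lies between $T_1$ and $T_2$. The inclusion $R_1(n)\subset R_2(n)$ is an isomorphism on fundamental groups, and $T_1$ is incompressible because $\rho_n(\partial T_1)\neq1$. Hence the region between $T_1$ and $T_2$ in $R_2(n)$ is a product $T\times I$. For large $n$ it embeds in $M_n$, and contains a $\lambda$-wide domain. Let $W$ be its complement.

The manifold $W$ is irreducible, and we check that it is atoroidal. Let $V$ be the Margulis tube or cusp on which $\gamma=\partial T_1$ lies, and put $W'=\overline{W-V}$. The manifold $M_n-V$ is hyperbolic \cite{Ko}, and $W'$ is obtained by cutting it along an incompressible surface. So $W'$ is atoroidal. A peripheral element at $V$ outside $\langle\gamma\rangle$ has nonzero intersection number with $T_1$, so $\langle\gamma\rangle$ is malnormal in $\pi_1(W')$. Thus every $\ZZ^2$ in $\pi_1(W)=\pi_1(W')*_{\langle\gamma\rangle}\pi_1(V)$ is conjugate into a factor, and is peripheral.

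By Lemma~\ref{lem:cut}, $R_1(n)$ maps into $W$. If $\alpha$ or $\beta$ is a rank one cusp, then the corresponding Margulis region also lies in $W$, and we adjoin the root $a_n$ or $b_n$ there. We obtain a two-generator subgroup of $\pi_1(W)$ which contains $\pi_1(T_1)$ and maps onto $\Gamma_n$. By Proposition~\ref{prop:embed}, it is carried by a genus two handlebody meeting $\partial W$ in $T_1$. The union of this handlebody with $T\times I$ satisfies (G1). This proves Theorem~\ref{thm:B}. \qed

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:knot}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:B} with $\lambda=\lambda_0$, and then Theorem~\ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knot}]
A nontrivial knot has tunnel number one exactly when its exterior has Heegaard genus two. In that case one side of the splitting is a genus two handlebody, so the group has two generators. The converse is Theorem~\ref{thm:main}.
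\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} C. Adams, {\it Hyperbolic 3-manifolds with two generators}, Comm. Anal. Geom. 4 (1996).
\bibitem{Ag} I. Agol, {\it The virtual Haken conjecture}, Doc. Math. 18 (2013).
\bibitem{AST} I. Agol, P. Storm and W. Thurston, {\it Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007).
\bibitem{ALSS} S. Aimi, D. Lee, S. Sakai and M. Sakuma, {\it Classification of parabolic generating pairs of Kleinian groups with two parabolic generators}, Rend. Istit. Mat. Univ. Trieste 52 (2020).
\bibitem{AIL} K. Akutagawa, M. Ishida and C. LeBrun, {\it Perelman's invariant, Ricci flow, and the Yamabe invariants of smooth manifolds}, Arch. Math. 88 (2007).
\bibitem{Ba} A. Basmajian, {\it Tubular neighborhoods of totally geodesic hypersurfaces in hyperbolic manifolds}, Invent. Math. 117 (1994).
\bibitem{BS} I. Biringer and J. Souto, {\it Thick hyperbolic 3-manifolds with bounded rank}, arXiv:1708.01774.
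\bibitem{BJ} S. Bleiler and A. Jones, {\it On two generator satellite knots}, Geom. Dedicata 104 (2004).
\bibitem{BW} M. Boileau and R. Weidmann, {\it The structure of 3-manifolds with two-generated fundamental group}, Topology 44 (2005).
\bibitem{BZ} M. Boileau and H. Zieschang, {\it Heegaard genus of closed orientable Seifert 3-manifolds}, Invent. Math. 76 (1984).
\bibitem{BZi} M. Boileau and B. Zimmermann, {\it The $\pi$-orbifold group of a link}, Math. Z. 200 (1989).
\bibitem{CG} D. Calegari and D. Gabai, {\it Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006); see also I. Agol, arXiv:math/0405568.
\bibitem{Ca} R. Canary, {\it Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).
\bibitem{ChG} J. Cheeger and M. Gromov, {\it Chopping Riemannian manifolds}, in Differential Geometry, Longman, 1991.
\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, {\it Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
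\bibitem{FHS} M. Freedman, J. Hass and P. Scott, {\it Least area incompressible surfaces in 3-manifolds}, Invent. Math. 71 (1983).
\bibitem{Ga} D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem{He} J. Hempel, {\it 3-manifolds}, Ann. of Math. Studies 86, 1976.
\bibitem{JS} W. Jaco and P. Shalen, {\it Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979).
\bibitem{JM} T. J{\o}rgensen and A. Marden, {\it Algebraic and geometric convergence of Kleinian groups}, Math. Scand. 66 (1990).
\bibitem{KR} I. Kapovich and K. Rafi, {\it On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. 8 (2014).
\bibitem{KW} I. Kapovich and R. Weidmann, {\it Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. 14 (2004).
\bibitem{Ki} R. Kirby, {\it Problems in low-dimensional topology}, in Geometric Topology, Amer. Math. Soc., 1997.
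\bibitem{KL} B. Kleiner and J. Lott, {\it Notes on Perelman's papers}, Geom. Topol. 12 (2008).
\bibitem{KS} E. Klimenko and M. Sakuma, {\it Two-generator discrete subgroups of $\mathrm{Isom}(\mathbb H^2)$ containing orientation-reversing elements}, Geom. Dedicata 72 (1998).
\bibitem{Ko} S. Kojima, {\it Isometry transformations of hyperbolic 3-manifolds}, Topology Appl. 29 (1988).
\bibitem{La} M. Lackenby, {\it Attaching handlebodies to 3-manifolds}, Geom. Topol. 6 (2002).
\bibitem{LS} D. Lee and M. Sakuma, {\it Parabolic generating pairs of genus-one 2-bridge knot groups}, arXiv:1508.03793.
\bibitem{Li} T. Li, {\it Rank and genus of 3-manifolds}, J. Amer. Math. Soc. 26 (2013).
\bibitem{Ma} A. Marden, {\it The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).
\bibitem{Mc} D. McCullough, {\it Compact submanifolds of 3-manifolds with boundary}, Quart. J. Math. 37 (1986).
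\bibitem{Mi} P. Miao, {\it Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).
\bibitem{My} R. Myers, {\it Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).
\bibitem{So} J. Souto, {\it Geometry, Heegaard splittings and rank of the fundamental group of hyperbolic 3-manifolds}, Geom. Topol. Monogr. 12 (2007).
\bibitem{Th} W. Thurston, {\it The geometry and topology of three-manifolds}, Princeton lecture notes.
\end{thebibliography}

\end{document}
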